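# The Erdős–Neumann-Lara conjecture holds up to a power of log log Δ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Neumann-Lara conjectured in 1979 that every oriented graph of maximum degree $\Delta$ has dichromatic number $O(\Delta/\log\Delta)$. The best known bound was $\Delta/3+2$. We prove the bound $O(\Delta(\log\log\Delta)^5/\log\Delta)$. More generally, we bound the dichromatic number of an arbitrary digraph, with only logarithmic dependence on the size of its largest bidirected clique.

## 1. Introduction

Digraphs are finite, without loops or parallel arcs. Degrees and distances refer to the underlying graph, and logarithms are natural unless a base is shown. The *dichromatic number* $\vec\chi(D)$ is the least number of acyclic sets that partition $V(D)$. A *biclique* is a set of vertices any two of which are joined by arcs in both directions. An *oriented graph* has no biclique of size two.

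Erdős and Neumann-Lara [5] conjectured that $\vec\chi(D)=O(\Delta/\log\Delta)$ for oriented graphs of maximum degree $\Delta$. Random tournaments show that this would be optimal. Bessy, Havet and Picasarri-Arrieta [2] close their study of chordal graphs with this conjecture. Their constructions show that maximum degree cannot be replaced by degeneracy or treewidth.

**Previous bounds.** To our knowledge, no $o(\Delta)$ bound was known. After work of Harutyunyan and Mohar [7], Golowich [6] proved $2\Delta/5+O(1)$. Kawarabayashi and Picasarri-Arrieta [8] improved this to $\Delta/3+2$; see [9] for a recent account.

More is known for undirected graphs with clique number $\omega\ge2$. Johansson proved $\chi=O(\omega\Delta\log\log\Delta/\log\Delta)$ (see [10]). Bonamy, Kelly, Nelson and Postle [3] proved $\chi=O(\Delta\sqrt{\log\omega/\log\Delta})$. OpenAI [11, 12] recently obtained $O_\omega(\Delta/\log\Delta)$, and the fractional chromatic number is $O(\omega\Delta/\log\Delta)$ [4]. These results give nothing for general oriented graphs, whose underlying graphs may be complete.

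**Theorem 1.** There is an absolute constant $C$ such that every digraph $D$ with maximum degree at most $\Delta\ge16$ and no biclique of size greater than $\omega\ge 1$ satisfies
$$\vec\chi(D)\le C\,\frac{\Delta}{\log\Delta}\,(\log\log\Delta)^3\big((\log\log\Delta)^2+\log\omega\big).$$
In particular, oriented graphs satisfy $\vec\chi(D)=O\big(\Delta(\log\log\Delta)^5/\log\Delta\big)$.

Thus the largest dichromatic number of an oriented graph of maximum degree $\Delta$ is $\Delta/(\log\Delta)^{1-o(1)}$. We do not remove the factor $(\log\log\Delta)^5$, so the conjecture in its exact form remains open.

The theorem has three further consequences.

1. An oriented graph with $n$ vertices and average degree $t\ge16$ has an acyclic set of size $\Omega\big(n\log t/(t(\log\log t)^5)\big)$. To see this, delete the vertices of degree above $2t$ and take a largest colour class. Aharoni, Berger and Kfir [1] conjectured a bound of order $n\log t/t$.
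2. Let $\tilde\Delta=\max_v\sqrt{d^+(v)d^-(v)}$. Oriented graphs satisfy $\vec\chi=o(\tilde\Delta)$, which proves the conjecture $\vec\chi\le\lceil\tilde\Delta/2\rceil+1$ of [7] for large $\tilde\Delta$. Indeed, vertices with $\min(d^+,d^-)\le\tilde\Delta/\sqrt{\log\tilde\Delta}$ can be coloured greedily. The others have degree at most $2\tilde\Delta\sqrt{\log\tilde\Delta}$, and Theorem 1 applies to them.
3. Applied to symmetric digraphs, Theorem 1 bounds the ordinary chromatic number. It improves the bounds quoted above when $\omega\ge(\log\log\Delta)^6$ and $\log\omega\le\log\Delta/(\log\log\Delta)^7$.

**Method.** We build an acyclic set by repeatedly selecting a vertex and deleting its in-neighbours, while tracking an entropy-minus-edges potential on vertex weights. This potential is due to Davies (see [4, 11]). From [11] we take the idea of extracting edge bounds from its optimality; Lemma 5 is a relative of the cross-mass bound there.

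Unlike [11], we cannot make triangles rare, because of tournaments. We instead add sets called *cells* to the potential and charge each of them as a clique. Weight deleted from a cell is restored inside that cell, and optimality forces the effects in different cells nearly to cancel. A fixed-point argument then turns large acyclic sets into a colouring.

We use the Chernoff and Hoeffding inequalities, the Lovász Local Lemma, and the following two classical theorems.

* **Motzkin–Straus.** In a graph with clique number at most $\omega$ and nonnegative vertex weights of total $s$, the sum of $w_uw_v$ over ordered adjacent pairs is at most $(1-1/\omega)s^2$.
* **Knaster–Kuratowski–Mazurkiewicz (KKM).** Let $K_v$, for $v\in V$, be closed subsets of the probability simplex on a finite set $V$. If every point $y$ lies in some $K_v$ with $y_v>0$, then the sets $K_v$ have a common point.

## 2. The potential

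Let $d$ be a sufficiently large integer. All implied constants are absolute. Put
$$L=\log d,\quad J=\lceil\log_2L\rceil,\quad M_j=L^{20j},\quad M=\omega L^{20J+100},$$
$$h=\log M,\quad x_j=200\cdot2^jh,\quad \lambda=d^{-1/2}.$$
Then $h=O(J^2+\log\omega)$. We assume $h\le L/J$, so that $M=d^{o(1)}$ and $L\le x_J\le L^2$.

Let $D$ have vertex set $V$, maximum degree at most $d$, and no biclique larger than $\omega$. Let $G$ be its underlying graph. Write $N^-[v]$ for $v$ together with its in-neighbours.

Each vertex has a *priority* $\pi_v>0$. We assume that any two priorities are equal or differ by a factor of at least $L^2$. The vertices of a given priority form a *class*.

A *cell* $a$ consists of a *level* $j_a\in\{1,\dots,J\}$, a *core* $C_a\subseteq V$ and a *territory* $U_a\subseteq V$, subject to three conditions:

* $C_a$ is a nonempty subset of the $G$-neighbourhood of some vertex;
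* every vertex of $U_a$ has a $G$-neighbour in $C_a$;
* $C_a\cup U_a$ lies in one class, whose priority we denote by $\pi_a$.

A *state* consists of a set $I\subseteq V$, weights $w:V\to[0,d]$, and a set of cells, which may overlap. A vertex is *live* if its weight is positive. We write $w(X)=\sum_{u\in X}w_u$, and similarly $\pi(X)$.

An edge of $G$ is *raw* if no core contains both its ends. Its *level* is the largest $j_a$ such that one end lies in $C_a$ and the other in $U_a$, or $0$ if there is no such cell. Define the symmetric kernel
$$\kappa(u,v)=\begin{cases}1&\text{if some core contains }u\text{ and }v\ (\text{possibly }u=v),\\ 2J-j&\text{if }uv\text{ is a raw edge of level }j,\\ 0&\text{otherwise.}\end{cases}$$
The potential of the state is
$$\begin{aligned}F={}&\sum_{u\text{ live}}\pi_u\Big(w_u\log\frac{e\lambda}{w_u}-d^{-2}\Big)-\frac12\sum_{u,v}\max(\pi_u,\pi_v)\,\kappa(u,v)\,w_uw_v\\&-\sum_a\pi_a\Big(x_{j_a}^2+x_0\,w(C_a)+\frac{w(U_a)}{M_{j_a}}\Big).\end{aligned}$$
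Put $\Psi=F+B\,\pi(I)$, where $B=KJhL$ and $K$ is a large absolute constant.

A *move at $v$* may change the weights of live vertices within distance 100 of $v$, and may create or destroy cells contained in that ball. If $v$ is live, the move may also add $v$ to $I$, provided it sets all weights on $N^-[v]$ to zero.

Let $g_v\ge0$ be the largest increase of $\Psi$ under a move at $v$. It is attained, by compactness and upper semicontinuity. Call $v$ *calm* if it is live and $g_v\le d^{-1000}\pi_v$.

**Proposition 2.** If $K$ is sufficiently large, then in every state the calm vertices carry at most half the weight of each class.

We prove this in Sections 4–6.

## 3. From Proposition 2 to Theorem 1

Put $\beta=L/(200KJ^2hd)$.

**Lemma 3.** Every digraph $D$ as in Section 2 has a random vertex set $I$ with the following properties.

* $I$ is a union of $2J$ acyclic sets.
* $\mathbb P(v\in I)\ge\beta/8$ for every vertex $v$.
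* There are independent random labels on the vertices such that each event $v\in I$ is determined by the labels within distance $d^{1309}$ of $v$.

*Proof.* First fix priorities as in Section 2. Start with $I=\emptyset$, no cells, and all weights equal to $w_0=L/(20Jd)$. The initial potential satisfies
$$F_0\ge\Big(\frac L3w_0-\frac L{10}w_0-d^{-2}\Big)\pi(V)\ge\frac{L^2}{100Jd}\,\pi(V).$$

In each round, activate every vertex independently with probability $d^{-302}$. An active vertex with no other active vertex within distance 300 performs a best move, chosen by a fixed local rule. Each vertex moves with probability at least $d^{-303}$, and the gains of simultaneous moves add. The set $I$ stays acyclic, since no selected vertex has an arc to one selected earlier or in the same round.

In every state $F\le3L\sum_v\pi_vw_v$, because live vertices with $w_v<d^{-3}$ contribute negatively. By Proposition 2, the conditional expected gain in a round is at least
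$$d^{-303}\sum_vg_v\ \ge\ d^{-1303}\cdot\frac1{2d}\sum_v\pi_vw_v\ \ge\ d^{-1305}F.$$
We always have $\Psi\le d\,\pi(V)$. Hence at some time during the first $d^{1308}$ rounds, $\mathbb EF\le d^{-2}\pi(V)$. Since $\Psi\ge F_0$ throughout and $I$ only grows, after $d^{1308}$ rounds we have
$$\mathbb E\,\pi(I)\ge\beta\,\pi(V).\tag{1}$$

We now equalise the inclusion probabilities. Given $y\in(0,\infty)^V$, choose independent uniform $\theta_v\in[0,1)$ and put
$$k_v=\lfloor\log_2y_v+\theta_v\rfloor,\qquad \pi_v=2^{k_v}\in[y_v/2,\,2y_v].$$
Partition $V$ according to $k_v$ modulo $2J$. On each part the priorities are admissible. Run the process on each part separately, and let $I$ be the union of the outputs. This set has the first and third properties.

Let $p_v(y)=\mathbb P(v\in I)$. This is continuous in $y$, because the law of $(k_v)_{v\in V}$ is continuous in total variation. By (1),
$$\sum_vy_vp_v(y)\ge\frac\beta4\sum_vy_v.$$
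Consequently, for a sufficiently small $\varepsilon>0$, every $y$ in the simplex satisfies $\sum_vy_vp_v(y+\varepsilon\mathbf 1)\ge\beta/8$. Apply KKM to the sets $K_v=\{y:p_v(y+\varepsilon\mathbf 1)\ge\beta/8\}$. A common point gives the second property. ∎

*Proof of Theorem 1.* We may assume that $\Delta$ is large. Put $d=\lfloor\Delta^{1/2000}\rfloor$. If $h>L/J$, the theorem follows from $\vec\chi\le\Delta+1$, so assume $h\le L/J$.

Suppose that the uncoloured vertices induce maximum degree at most $\Delta'$, where $\Delta/\log\Delta\le\Delta'\le\Delta$. Partition them into $q=\lceil2\Delta'/d\rceil$ parts so that each has at most $d$ neighbours in every part. Such a partition exists by the Local Lemma, since a random partition fails at a given vertex with probability at most $qe^{-d/6}$.

Apply Lemma 3 independently to the parts, and colour the resulting sets with $2Jq\le6J\Delta'/d$ new colours. The number of neighbours of a given vertex that remain uncoloured is a sum of $q$ independent variables in $[0,d]$. Its mean is at most $(1-\beta/8)\Delta'$. By Hoeffding's inequality, it exceeds $(1-\beta/16)\Delta'$ with probability at most $\exp(-\Delta/d^4)$.

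Each of these bad events is mutually independent of all but $\Delta^{3d^{1309}}$ others. By the Local Lemma we can avoid them all.

Thus $6J\Delta'/d$ colours suffice to lower the degree bound by $\beta\Delta'/16$. Repeat until the bound is below $\Delta/\log\Delta$, and finish greedily. The total number of colours is at most
$$\frac{96J\Delta}{\beta d}+\frac\Delta{\log\Delta}+1=O\Big(\frac{J^3h\,\Delta}{L}\Big).\qquad∎$$

## 4. Structure near calm vertices

Fix a state and a class, and rescale all priorities so that this class has priority 1. Let $W$ be its weight and $S$ its set of calm vertices. Until the last step of Section 6, *vertex* means a live vertex of this class, and sets and vectors are restricted to such vertices.

Everything below lies within distance 40 of $S$, and the lemmas are asserted only there. Each vector we use, and each move we test, is supported within distance 100 of a single calm vertex. This follows from the constructions, since two vertices of a core are at distance at most 2. In particular, no tested move can gain more than $d^{-1000}$. No constant below depends on $K$.

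Write
$$\langle f,g\rangle=\sum_uw_uf(u)g(u),\qquad \kappa_v=\kappa(v,\cdot),\qquad (\kappa f)(v)=\langle\kappa_v,f\rangle.$$
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are also weighted by $w$. Let $N(v)$ be the set of vertices joined to $v$ by raw edges, and $N_j(v)$ the set of those joined by raw edges of level at most $j$. Let $\kappa^j$ equal $\kappa$ on raw edges of level at most $j$, and zero elsewhere.

### Optimality conditions

Every vertex has $w_u\ge d^{-3}$, since otherwise setting $w_u=0$ gains more than $d^{-3}$. Hence $|\partial^2F/\partial w_u^2|\le3d^3$ near $w_u$.

Testing a decrease of $w_u$ by $d^{-500}$ gives $\partial F/\partial w_u\ge-d^{-490}$. This derivative is at most $\log(\lambda/w_u)$, so $w_u\le2\lambda$. We may therefore also test an increase, and obtain $|\partial F/\partial w_u|\le d^{-490}$. Writing out the derivative gives
$$\sum_{u'\in V}\max(1,\pi_{u'})\kappa(u,u')w_{u'}+x_0\,|\{a:u\in C_a\}|+\sum_{a:\,u\in U_a}\frac1{M_{j_a}}\le3L,\tag{2}$$
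where the first sum includes the other classes.

In particular, $\kappa1\le3L$, $w(C_a)\le3L$ and $w(N(u))\le3L/J$. Each vertex lies in at most $L$ cores and in at most $M$ sets $C_a\cup U_a$.

For a vector $\psi\ge-1$, define
$$H(\psi)=\big\langle(1+\psi)\log(1+\psi)-\psi,\,1\big\rangle,\qquad \mathcal D(\psi)=H(\psi)+\tfrac12\langle\psi,\kappa\psi\rangle.$$
Suppose $\|\psi\|_1\le d/2$. Expanding $F$ shows that replacing $w$ by $w(1+\psi)$ decreases it by at most $\mathcal D(\psi)+d^{-450}$, since the linear term is at most $d^{-490}\|\psi\|_1$ in absolute value. So if a subsequent change of cells increases $F$ by $\sigma$, then
$$\sigma\le\mathcal D(\psi)+d^{-400}.\tag{3}$$
We may always take $\sigma=0$.

Define the *energy* of any real vector by
$$\mathcal E(\psi)=4\|\psi\|_2^2+\langle\psi,\kappa\psi\rangle.$$
Since $H(\psi)\le\|\psi\|_2^2$, we have $\mathcal D(\psi)\le\frac12\mathcal E(\psi)-\|\psi\|_2^2$. Scale a nonzero $\psi$ so that $\|\psi\|_\infty=d^{-101}$. Then $\|\psi\|_2^2\ge d^{-205}$, and (3) gives $\mathcal E(\psi)\ge0$. Thus $\mathcal E$ is positive semidefinite. This fact and (2) give, respectively,
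$$\mathcal E\Big(\sum_{i=1}^k\psi_i\Big)\le k\sum_{i=1}^k\mathcal E(\psi_i),\qquad \mathcal E(\psi)\le4L\|\psi\|_\infty\|\psi\|_1.\tag{4}$$

### Cells

**Lemma 4.** Let $a$ be a cell.

(a) $w(C_a)\ge x_{j_a}$.

(b) $\kappa1_{C_a}\ge1/(2M_{j_a})$ on $U_a$.

(c) $w(C_a\cap C_b)\le M^{-100}$ for every cell $b\ne a$.

*Proof.* Write $s=w(C_a)$.

(a) Take $\psi=-1_{C_a}$ and destroy $a$. By (3), $x_{j_a}^2\le s+s^2/2+1$, so $s\ge x_{j_a}$.

(b) Removing $u$ from $U_a$ saves $w_u/M_{j_a}$. It at most doubles $\kappa$ on raw edges from $u$ to $C_a$, and so costs at most $w_u\,\kappa1_{C_a}(u)$.

(c) By symmetry assume $j_a\le j_b$. Suppose that $Z=C_a\cap C_b$ has weight above $M^{-100}$, and take $\psi=\frac{s}{w(Z)}1_Z-1_{C_a}$. This vector has mean zero and $\kappa=1$ on $C_a\times C_a$. Hence
$$\mathcal D(\psi)=H(\psi)=s\log(s/w(Z))\le101hs.$$
After this change, the live part of $C_a$ lies in $C_b$. Destroy $a$, and add to $U_b$ the vertices of $U_a$ that have a neighbour in $Z$. Neither the kernel on live pairs nor the total territory charge increases. We save at least $x_0s=200hs$, contradicting (3). ∎

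By (a), there are at most $LW$ cells in the region under consideration. Call a set *null* if its weight is at most $M^{-50}$. By (c), any $M^{20}$ cores are pairwise disjoint outside a null set.

**Lemma 5.** Each of the following sets has weight at most $M^{-10}$.

(a) $\{v:w(N_j(v)\cap U)>10x_j\}$, where $0\le j\le J$ and $w(U)\le M_{j+1}$.

(b) $\{v:w(N(v)\cap U)>w(U)/100\}$, where $U$ is a core.

*Proof.* The set in (a) is empty when $j=J$, so assume $j<J$ there. Suppose that either set has weight above $M^{-10}$. Each of its members has neighbours of total weight at least 1 in $U$, and $w(U)\le M$. By averaging, it has a subset $Z$ inside the neighbourhood of one vertex of $U$, with $M^{-11}\le w(Z)\le1$.

Let $1\le i\le J$ and $x_i\le z\le L^2$. Take $\psi=z1_Z/w(Z)$. Then create a cell of level $i$ with core $Z$ and a territory of weight at most $M_i$ disjoint from $Z$.

We have $H(\psi)\le13hz$. Setting the kernel to 1 on $Z\times Z$ saves at least $\frac12\langle\psi,\kappa\psi\rangle-\frac12(z+1)^2$. So, before counting any saving on edges to the territory, the net cost $\mathcal D(\psi)-\sigma$ is at most
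$$13hz+\tfrac12(z+1)^2+x_i^2+x_0(z+1)+1\le3z^2.$$

For (a), take $i=j+1$ and $z=2x_j$. Let the territory consist of the vertices of $U\setminus Z$ with a neighbour in $Z$. The kernel drops by at least 1 on each raw edge of level at most $j$ from $Z$ to the territory. This saves at least $z(10x_j-1)>4z^2$, contradicting (3).

For (b), note that $Z\cap U=\emptyset$. Take $i=1$, $z=w(U)$ and an empty territory, and also add $-1_U$ to $\psi$. Since $\kappa\ge J$ on raw edges, this adds at most $z+z^2/2-Jz^2/100$ to the cost. Again (3) is contradicted. ∎

The next lemma is the source of cancellation. It uses the fact that the weight of a core can be concentrated on a small subset with no quadratic cost.

**Lemma 6.** Let $\chi$ and $\phi$ have sup norm at most $L^2$ and supports of weight at most $M^{11}$. Suppose that $\chi$ is supported on $C_a$ and $\langle\chi,1\rangle=0$. Suppose that $|\phi|\le t$ outside a null set, where $1\le t\le L$. Then
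$$|\langle\chi,\kappa\phi\rangle|\le\|\chi\|_1\Big(50th+\frac{\mathcal E(\phi)}{t\,x_{j_a}}\Big)+M^{-19}.$$

*Proof.* If $\|\chi\|_1<M^{-20}$, the claim follows from $\kappa1\le3L$. Assume otherwise. Setting $\phi$ to zero on the null set changes both sides by at most $M^{-40}$. So it suffices to treat $|\phi|\le t$ and prove the bound without its last term.

Let $s=w(C_a)$, and let $\chi_+,\chi_-$ be the positive and negative parts of $\chi$. Put
$$f_\pm=\frac{2s\chi_\pm}{\|\chi\|_1}-1_{C_a},\qquad\text{so that}\qquad\chi=\frac{\|\chi\|_1}{2s}(f_+-f_-).$$
Each $f\in\{f_+,f_-\}$ is at least $-1$ and has mean zero on $C_a$. Hence $\langle f,\kappa f\rangle=0$. Also $H(f)\le s\log\|1+f\|_\infty\le21hs$.

Apply (3) to $(f\pm\phi/t)/2$. By convexity of $H$,
$$-d^{-400}\le\frac12H(f)+\frac{\mathcal E(\phi)}{8t^2}\pm\frac{\langle f,\kappa\phi\rangle}{4t}.$$
Thus $|\langle f,\kappa\phi\rangle|\le43ths+\mathcal E(\phi)/(2t)$. The result follows from $s\ge x_{j_a}$. ∎

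For cells $b,c$, let $\bar\kappa_b=\kappa1_{C_b}/w(C_b)$. This is the weighted average of $\kappa_v$ over $v\in C_b$. Let $\bar\kappa_{bc}$ be the weighted average of $\kappa$ over $C_b\times C_c$. Put $\delta_j=105\sqrt{h/x_j}$.

**Lemma 7.** We have $\bar\kappa_{bc}\le2$. Moreover, the set
$$E(b,c)=\{v\in C_b:|\bar\kappa_c(v)-\bar\kappa_{bc}|>\delta_{\min(j_b,j_c)}\}$$
has weight at most $2M^{-10}$.

*Proof.* The first claim follows by expanding $\mathcal E\big(1_{C_b}/w(C_b)-1_{C_c}/w(C_c)\big)\ge0$ and using Lemma 4(a).

If the second fails, there is $Z\subseteq E(b,c)$ of weight above $M^{-10}$ on which the deviation has one sign. Put $x=\min(x_{j_b},x_{j_c})$ and apply Lemma 6 with
$$t=1,\qquad\chi=1_Z-\frac{w(Z)}{w(C_b)}1_{C_b},\qquad\phi=\frac{\sqrt{hx}}{w(C_c)}1_{C_c}.$$
Here $\|\chi\|_1\le2w(Z)$ and $\mathcal E(\phi)\le2hx$. We obtain $105h\,w(Z)\le104h\,w(Z)+M^{-19}$, which is false. ∎

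**Lemma 8.** Let $\mathcal A$ be a family of at most $M^{10}$ cells of level $j$. Let $\phi=\sum_{c\in\mathcal A}\chi_c$, where $\chi_c$ is supported on $C_c$ and $|\chi_c|=O(1)$. Then
$$\langle\phi,\kappa\phi\rangle=\langle\phi,\kappa^j\phi\rangle+\sum_{c\in\mathcal A}\langle\chi_c,1\rangle^2+O(M^{-10}).$$

*Proof.* Let $X$ be the union of these cores, so $w(X)\le M^{11}$. Discard the null set of vertices lying in two of them; this is absorbed by the error term.

The two main terms on the right now account for all pairs $(u,u')$, except some with $u\in C_a$ and $u'\in C_a\cup U_a$, or vice versa, for a cell $a\notin\mathcal A$. For fixed $u'$ there are at most $M$ such cells $a$. Each satisfies $w(C_a\cap X)\le M^{-90}$, by Lemma 4(c). So the omitted pairs have total product weight at most $2M^{-78}$. ∎

## 5. Energy estimates

Put $\varepsilon_a=1/(L^{10}M_{j_a})$. Say that a cell $c$ is *linked to* $a$ if $\langle\kappa1_{C_a},1_{C_c}\rangle\ge\varepsilon_a$. The *range* of $a$ is
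$$R_a=\{u:\kappa1_{C_a}(u)\ge\varepsilon_a\}\ \cup\bigcup_{c\text{ linked to }a}C_c.$$

By (2), $\|\kappa1_{C_a}\|_1\le9L^2$, so at most $9L^3/\varepsilon_a\le M$ cells are linked to $a$. Also $\sum_a\kappa1_{C_a}\le3L^2$ pointwise, so a given cell is linked to at most $9L^{13}M_J$ cells. These bounds and Lemma 4(b) give
$$C_a\cup U_a\subseteq R_a,\qquad w(R_a)\le M_{j_a+1},\qquad\text{each vertex lies in at most }M\text{ ranges}.\tag{5}$$

A cell $c$ is *popular for* a vertex $z$ if $w(N(z)\cap C_c)\ge1/(L^5M_{j_c})$. At most $L^7M_j$ cells of level $j$ are popular for $z$, and at most $M$ in all. No popular core contains $z$. Let $X_0(z)$ be the part of $N(z)$ outside all popular cores.

Call $z$ *regular* if every cell $c$ popular for $z$ satisfies
$$w(N_{j_c}(z)\cap R_c)\le10x_{j_c}\qquad\text{and}\qquad w(N(z)\cap C_c)\le w(C_c)/100.$$
By Lemma 5 and (5), the irregular vertices have total weight at most $2LWM^{-10}$.

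### 5.1. Restoring weight inside cores

A *compensator* for $c$ is a vector $\nu_c$ supported on $C_c$ with $0\le\nu_c\le2/w(C_c)$ and $\langle\nu_c,1\rangle=1$. Given a compensator and a vector $\rho_c$ on $C_c$, put
$$\hat\rho_c=\rho_c-\langle\rho_c,1\rangle\nu_c.$$
This vector has mean zero, and it satisfies $\|\hat\rho_c\|_p\le3\|\rho_c\|_p$ for $p=1,2,\infty$.

**Lemma 9.** Let $z$ be regular and $Y\subseteq N(z)$. In each of the following cases,
$$\mathcal E(\phi)=O(Jh\,w(Y)+1).$$

(a) $\phi$ is supported on $Y\subseteq X_0(z)$, and $|\phi|=O(1)$.

(b) $Y\subseteq N_j(z)$ and $\phi=\sum_c\hat\rho_c$, summed over at most $M^{10}$ cells of level $j$. Each $\rho_c$ is supported on $Y\cap C_c$, and $|\rho_c|=O(1)$.

(c) $\phi=\sum_c\hat\rho_c$, summed over cells of level $j$ popular for $z$. Each $\rho_c$ is supported on $Y\cap C_c$, and $|\rho_c|=O(\delta_j)$.

*Proof.* (a) It suffices to bound $\langle1_Y,\kappa1_Y\rangle$. Raw edges of level 0 contribute $O(Jx_0w(Y)+1)$, by Lemma 5(a) with $U=Y$.

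Every other contributing pair has one member in some $C_a$ and the other in $C_a\cup U_a$. Since $Y\subseteq X_0(z)$, every cell satisfies $w(C_a\cap Y)\le1/(L^5M_{j_a})$. By (2), these pairs contribute at most
$$4J\sum_{u\in Y}w_u\sum_{a:\,u\in C_a\cup U_a}\frac1{L^5M_{j_a}}=o(1).$$

(b) By (4), we may treat unpopular and popular cells separately.

For the unpopular cells, $\sum_c\rho_c$ satisfies (a) after removal of a null set. The vector $\sum_c\langle\rho_c,1\rangle\nu_c$ has sup norm $O(L/M_1)$ and 1-norm $O(L)$. Its energy is $o(1)$ by (4).

Now suppose all the cells are popular. For each $c$, let $\phi_c$ be obtained from $\phi$ by replacing every $\rho_{c'}$ with $\rho_{c'}1_{R_c}$, keeping the compensators. Since $z$ is regular, there is a constant $A\ge1$ with two properties. First, $|\phi_c|\le A$ outside a null set. Second, $\phi_c$ is a sum of mean-zero vectors on cores of level $j$, whose 1-norms total at most $Ax_j$.

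Apply Lemma 6 to each of these vectors, with $t=2A$. This gives
$$\mathcal E(\phi_c)\le O(hx_j)+\tfrac12\mathcal E(\phi_c).$$
Hence $\mathcal E(\phi_c)=O(hx_j)$. A second application of Lemma 6 gives
$$|\langle\hat\rho_c,\kappa\phi_c\rangle|\le O(h)\|\rho_c\|_1+M^{-19}.$$

The difference $\phi-\phi_c$ consists of vectors supported outside $R_c$, and of multiples of compensators of cells not linked to $c$. We have $\kappa1_{C_c}<\varepsilon_c$ outside $R_c$. We also have $\langle\kappa1_{C_c},\nu_{c'}\rangle<\varepsilon_c$ if $c'$ is not linked to $c$, because $\nu_{c'}\le1$. Since $\sum_{c'}\|\rho_{c'}\|_1=O(L)$, it follows that
$$|\langle\hat\rho_c,\kappa(\phi-\phi_c)\rangle|=O(L\varepsilon_c).$$
Summing the last two estimates over the at most $L^7M_j$ popular cells gives $\langle\phi,\kappa\phi\rangle=O(h\,w(Y)+1)$. Finally, $\|\phi\|_2^2=O(w(Y)+1)$.

(c) The union $X$ of these cores has weight at most $3L^8M_j\le M_{j+1}$. By Lemma 8, and then Lemma 5(a) with $U=X$,
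$$\langle\phi,\kappa\phi\rangle\le\sum_uw_u\phi(u)^2\,\kappa^j1_X(u)+o(1)\le20Jx_j\|\phi\|_2^2+o(1).$$
Since $\|\phi\|_2^2=O(h\,w(Y)/x_j+M^{-10})$, the claim follows. ∎

### 5.2. Edges of higher level

Lemma 9(b) lets us delete a neighbour $u\in C_c$ of $v$ when the level of $uv$ is at most $j_c$. If the level is higher, it typically comes from a cell $b$ with $v\in C_b$. We handle these edges by averaging over $v\in C_b$. In this subsection, $b$ ranges over cells whose cores meet $S$.

Say that $b$ and $b'$ *interact* if
$$\langle1_{R_b},\,1_{R_{b'}}+\kappa1_{R_{b'}}\rangle\ge M^{-3}.$$
By (5), the sum of the left side over all $b'$ is at most $M^3$. So at most $M^6$ cells interact with $b$. Lemma 4(c) now gives
$$w\{v\in C_b:\ v\in C_{b'}\text{ for some }b'\ne b\text{ interacting with }b\}\le M^{-94}.\tag{6}$$

Let $\mathcal F_b$ consist of the cells $c$ with $j_c<j_b$ that are linked to $b$ or satisfy $w(C_c\cap U_b)\ge M^{-3}$. Then $|\mathcal F_b|\le M^5$. By Lemma 4(b),
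$$w(C_c\cap U_b)\le2L^{-10}\quad\text{if }c\text{ is not linked to }b.\tag{7}$$

For $c\in\mathcal F_b$, put $\alpha_{bc}=1/(2J-j_b-\bar\kappa_{bc})$. By Lemma 7, $0<\alpha_{bc}\le2/J$. Define a self-adjoint operator by
$$T_{bc}f=\begin{cases}\alpha_{bc}1_{C_c}\Big(f-\dfrac{\langle f,1_{C_c}\rangle}{w(C_c)}\Big)&\text{if }c\text{ is linked to }b,\\[2mm] \alpha_{bc}1_{C_c\cap U_b}\,f&\text{otherwise.}\end{cases}$$
For $v\in C_b$, set
$$\xi_v^{b,c}=T_{bc}(\kappa_v-\bar\kappa_b),\qquad \Xi_v^{b,j}=\sum_{c\in\mathcal F_b,\ j_c=j}\xi_v^{b,c}.$$
Each $\xi_v^{b,c}$ is supported on $C_c\cap R_b$ and has sup norm at most 8. Moreover, $\sum_{v\in C_b}w_v\xi_v^{b,c}=0$.

**Lemma 10.** We have
$$\sum_b\sum_j\sum_{v\in C_b}w_v\,\mathcal E(\Xi_v^{b,j})=O(hLW).$$

*Proof.* We first bound the 1-norms. We have
$$\|\xi_v^{b,c}\|_1\le\frac4J\langle\kappa_v+\bar\kappa_b,\,1_{C_c\cap R_b}\rangle.$$
The cores in $\mathcal F_b$ are disjoint outside a null set, and $\bar\kappa_b$ is the average of $\kappa_v$ over $C_b$. Hence
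$$\sum_b\sum_{c\in\mathcal F_b}\sum_{v\in C_b}w_v\|\xi_v^{b,c}\|_1\le\frac8J\sum_vw_v\sum_{b:\,v\in C_b}\big(\kappa1_{R_b}(v)+M^{-1}\big)=O(LW/J).\tag{8}$$
For the last step, the inner sum is at most $3L+o(1)$ when no two of its cells interact. It is always $O(L^2)$, and by (6) the remaining vertices $v$ have weight at most $LWM^{-94}$.

Apply Lemma 8 to $\Xi_v^{b,j}$. The term $\langle\xi_v^{b,c},1\rangle^2$ vanishes when $c$ is linked to $b$. Otherwise it is at most $\|\xi_v^{b,c}\|_1$, by (7). Thus (8) bounds the total contribution of these terms. It also bounds that of the terms $4\|\Xi_v^{b,j}\|_2^2$, since $|\Xi_v^{b,j}|\le8$ outside a null set. It remains to bound the sum over $b$ and $j<j_b$ of
$$Q_{b,j}=\sum_{v\in C_b}w_v\langle\Xi_v^{b,j},\kappa^j\Xi_v^{b,j}\rangle.$$

Fix $b$ and $j$. For $u\in R_b$, define
$$\chi_u(v)=1_{C_b}(v)\,\Xi_v^{b,j}(u),\qquad\phi_u=\sum_{c\in\mathcal F_b,\ j_c=j}T_{bc}\,\kappa^j(u,\cdot).$$
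By self-adjointness, $(\kappa^j\Xi_v^{b,j})(u)=\langle\phi_u,\kappa_v-\bar\kappa_b\rangle$. Since $\langle\chi_u,1\rangle=0$, interchanging the sums gives
$$Q_{b,j}=\sum_{u\in R_b}w_u\langle\chi_u,\kappa\phi_u\rangle.\tag{9}$$

Suppose that $u$ is regular and $w(N_{j_b}(u)\cap R_b)\le10x_{j_b}$. Then $\phi_u$ has the form in Lemma 9(b), with $z=u$, $Y=N_j(u)\cap R_b$ and uniform compensators, except that the compensation is missing in unlinked cells. By (7), the missing vector has sup norm $O(L^{-9})$ and 1-norm $O(L)$, so its energy is $o(1)$. Therefore
$$\mathcal E(\phi_u)=O(Jhx_{j_b}).$$
Also $|\phi_u|=O(1)$ outside a null set. Lemma 6, applied on $C_b$, now gives
$$|\langle\chi_u,\kappa\phi_u\rangle|\le O(Jh)\|\chi_u\|_1+M^{-19}.$$
By (8), these terms contribute $O(hLW)$ to the sum of (9) over all $b$ and $j$.

Every other term satisfies the trivial bound $|\langle\chi_u,\kappa\phi_u\rangle|=O(L^4)$. Irregular vertices have total weight at most $2LWM^{-10}$, and each lies in at most $M$ ranges. For each $b$, the vertices with $w(N_{j_b}(u)\cap R_b)>10x_{j_b}$ have weight at most $M^{-10}$, by Lemma 5(a). So all other terms contribute $O(W)$. ∎

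## 6. Proof of Proposition 2

Suppose that $w(S)>W/2$. We find a calm vertex that can be added to $I$ while decreasing $F$ by only $O(JhL)$. For large $K$ this move increases $\Psi$ by more than 1, which is a contradiction.

### Step 1: choosing the vertex

Call a cell *own* for $v$ if its core contains $v$. Call $v\in S$ *good* if it is regular and every own cell $b$ satisfies the following conditions.

1. No other own cell interacts with $b$.
2. $v\notin E(b,c)$ for every $c\in\mathcal F_b$.
3. $w(C_b\setminus N^-[v])\ge w(C_b)/M$.

The vertices of $S$ that are irregular or fail condition 1 or 2 have weight $o(W)$, by the bound on irregular vertices, (6) and Lemma 7.

Condition 3 is the only place where we use the bound on bicliques. Let $Z\subseteq C_b$ be the set where it fails. Apply Motzkin–Straus to the graph on $Z$ whose edges are the pairs joined by arcs in both directions. The other ordered pairs, including the diagonal, have total product weight at least $w(Z)^2/\omega$. In each such pair of distinct vertices, one is not an in-neighbour of the other. Hence
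$$\frac{w(Z)^2}{\omega}\le w(Z)\Big(\frac{2w(C_b)}M+2\lambda\Big).$$
This gives $w(Z)\le L^{-99}w(C_b)$. Summing over $b$, the vertices failing condition 3 have weight $o(W)$.

So the good vertices have weight at least $W/3$. By Lemma 10, there is a good $v$ with
$$\sum_{b\text{ own}}\sum_j\mathcal E(\Xi_v^{b,j})=O(hL).$$
Fix this $v$. From now on, *own* and *popular* refer to $v$.

Put $\xi=\sum_{b\text{ own}}\sum_j\Xi_v^{b,j}$. For fixed $j$, the cross terms in the energy between different own cells total $O(L^4M^{-3})$, by condition 1. Applying (4) to the sum over $j$ gives
$$\mathcal E(\xi)=O(JhL).\tag{10}$$

### Step 2: the values of $\xi$

Let $\mathcal B$ consist of the popular cells, the cells $a$ with $v\in C_a\cup U_a$, and the cells in $\mathcal F_b$ for own $b$. Then $|\mathcal B|\le M^6$. Let $\Omega$ be the union of the following sets:

* $\{v\}$, and the set of vertices lying in the cores of two cells of $\mathcal B$;
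* $R_b\cap R_{b'}$, for distinct own cells $b,b'$;
* $C_c\cap U_b$, for own $b$ and popular $c$ with $w(C_c\cap U_b)<M^{-3}$;
* $E(c,b)$, for own $b$ and $c\in\mathcal F_b$.

By Lemma 4(c), condition 1 and Lemma 7, we have $w(\Omega)\le1/M$.

Let $u\notin\Omega$. At most one term $\xi_v^{b,c}(u)$ is nonzero, so $|\xi(u)|\le8$. We record three further facts.

**(i)** *If $u$ lies in an own core, then $\xi(u)=0$.* Indeed, suppose $u\in C_b$ with $b$ own. Then $u$ lies in no other own range, and in no core from $\mathcal F_b$.

**(ii)** *If $u\notin N(v)$, then $\xi(u)\le4/J$.* By (i) we may assume $\kappa(v,u)=0$. Then $\xi_v^{b,c}(u)\le\alpha_{bc}\bar\kappa_{bc}\le4/J$.

**(iii)** *If $u\in N(v)\cap C_c$, where $c$ is popular and $uv$ has level greater than $j_c$, then $\xi(u)=1+O(\delta_{j_c})$.*

To prove (iii), let $b$ be a cell that determines the level of $uv$. We cannot have $u\in C_b$ and $v\in U_b$, since then $u\in\Omega$. So $b$ is own and $u\in U_b$. Since $u\notin\Omega$, we have $c\in\mathcal F_b$. According as $c$ is or is not linked to $b$, the value $\xi(u)$ equals
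$$\alpha_{bc}\big(2J-j_b-\bar\kappa_b(u)-\bar\kappa_c(v)+\bar\kappa_{bc}\big)\qquad\text{or}\qquad\alpha_{bc}\big(2J-j_b-\bar\kappa_b(u)\big).$$
Both $\bar\kappa_b(u)$ and $\bar\kappa_c(v)$ are within $\delta_{j_c}$ of $\bar\kappa_{bc}$, because $u\notin E(c,b)$ and $v\notin E(b,c)$. The definition of $\alpha_{bc}$ now gives (iii).

### Step 3: deleting the raw neighbours

Put $\rho=(\xi-1)1_{N(v)\setminus\Omega}$, so that $|\rho|\le9$. For each popular $c$, let
$$\nu_c=\frac{1_{C_c\setminus N(v)}}{w(C_c\setminus N(v))}.$$
This is a compensator, since $v$ is regular. Define
$$\phi'=-\xi+\rho-\sum_{c\text{ popular}}\langle\rho,1_{C_c}\rangle\nu_c.$$

Split $\rho$ into $2J+1$ pieces with disjoint supports. One piece is its restriction to $X_0(v)$. For each $j$, take its restriction to the popular cores of level $j$, and split this into the parts inside and outside $N_j(v)$.

With their compensations, these pieces fall under Lemma 9(a), (b) and (c), respectively. The last case uses (iii). Since $w(N(v))\le3L/J$, inequality (4) gives
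$$\mathcal E(\phi'+\xi)\le(2J+1)\cdot O\big(Jh\,w(N(v))+J\big)=O(JhL).$$
Together with (10), this yields $\mathcal E(\phi')=O(JhL)$.

Outside $\Omega$, the vector $\phi'$ equals $-1$ on $N(v)$ and $0$ on the own cores. At every other vertex outside $\Omega$, it lies between $-4/J-9/99$ and $9$, by (ii) and regularity.

Define $\phi$ by changing $\phi'$ on $\Omega$: set it to $0$ on own cores and to $-1$ on the rest of $\Omega$. The change has sup norm $O(L^2)$ and $w(\Omega)\le1/M$, so its energy is $o(1)$. Thus
$$-1\le\phi\le9,\qquad\mathcal E(\phi)=O(JhL).\tag{11}$$
The vector $\phi$ vanishes on the own cores. It equals $-1$ on every vertex of $N^-[v]$ outside those cores.

### Step 4: deleting in-neighbours in the own cores

For each own cell $b$, let $P_b$ be the set of vertices of $C_b\setminus N^-[v]$ that lie in no other own core. By condition 3 and Lemma 4(c), $w(P_b)\ge w(C_b)/(2M)$. Put
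$$\zeta_b=\frac{w(C_b)}{w(P_b)}1_{P_b}-1_{C_b},\qquad\zeta=\max\Big(-1,\sum_{b\text{ own}}\zeta_b\Big).$$
The maximum changes the sum only on a null set.

Each $\zeta_b$ has mean zero on its core, so $\langle\zeta_b,\kappa\zeta_b\rangle=0$. For distinct own cells, condition 1 gives $|\langle\zeta_b,\kappa\zeta_{b'}\rangle|\le4M^2M^{-3}$. Finally, $\sum_bw(C_b)\le3L+o(1)$, by (2) and Lemma 4(c). Therefore
$$\mathcal D(\zeta)\le\sum_{b\text{ own}}w(C_b)\log(2M)+o(1)=O(hL).\tag{12}$$
The vectors $\zeta$ and $\phi$ have disjoint supports. Their sum equals $-1$ on all live vertices of $N^-[v]$ in the class of $v$.

### Step 5: combining the changes

We now allow vectors on live vertices of all classes. Extend $\mathcal D$ and $\mathcal E$ by weighting vertex terms by $\pi_u$ and pair terms by $\max(\pi_u,\pi_{u'})$. We still have $\mathcal D\le\mathcal E/2$.

Let $\Lambda(\psi)$ be the decrease in $F$ when $w$ is replaced by $w(1+\psi)$, with the cells unchanged. In $\Lambda$ we do not count the refund $\pi_ud^{-2}$ for vertices that cease to be live. Then $\Lambda-\mathcal D$ is linear. Also $\Lambda\ge-1$ for every move at $v$, because $v$ is calm.

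Suppose that $\psi_1\ge-1$ and $-1\le\psi_2\le9$ have disjoint supports. The terms linear in $\psi_2$ cancel in the following sum:
$$\Lambda(\psi_1+\psi_2)+9\Lambda(\psi_1-\psi_2/9)=10\Lambda(\psi_1)+\mathcal D(\psi_2)+9\mathcal D(-\psi_2/9).$$
So if $\psi_1-\psi_2/9$ gives a move at $v$ and $\mathcal E(\psi_2)\ge0$, then
$$\Lambda(\psi_1+\psi_2)\le10\Lambda(\psi_1)+\mathcal E(\psi_2)+9.\tag{13}$$

Let $Y^-$ and $Y^+$ be the sets of live $G$-neighbours of $v$ with priority below 1 and above 1, respectively. By (2) and the gap between priorities,
$$w(Y^-)\le L,\qquad\sum_{u\in Y^-}\pi_uw_u\le\frac1L,\qquad w(Y^+)\le\frac1L,\qquad\sum_{u\in Y^+}\pi_uw_u\le L.$$
For $Y\in\{Y^-,Y^+\}$, it follows that
$$0\le\mathcal E(1_Y)\le\big(4+4Jw(Y)\big)\sum_{u\in Y}\pi_uw_u=O(L).$$

By (12), $\Lambda(\zeta)\le\mathcal D(\zeta)+d^{-450}=O(hL)$. Starting from $\zeta$, apply (13) three times, adding $\phi$, then $-1_{Y^-}$, then $-1_{Y^+}$. All vectors involved have 1-norm $d^{o(1)}$, so the weights stay below $d$ and the moves are allowed. Using (11), we obtain
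$$\Lambda(\zeta+\phi-1_{Y^-}-1_{Y^+})\le K_0JhL$$
for an absolute constant $K_0$ independent of $K$.

This change sets every weight on $N^-[v]$ to zero, so we may also add $v$ to $I$. With $K=K_0+1$, the move increases $\Psi$ by at least $JhL>1$. This contradicts the calmness of $v$, and completes the proofs of Proposition 2 and Theorem 1. ∎
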